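\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\lv}[1]{\langle #1\rangle}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}\,n}
\newcommand{\Vacate}{\mathsf{Vacate}}
\newcommand{\Cancel}{\mathsf{Cancel}}
\title{Subpolynomial-Time Dynamic Vizing Coloring,\\ via Balanced Outlines and Absorbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that Vizing's theorem can be maintained in subpolynomial time. For every degree bound $\Delta$, our randomized algorithm keeps a proper $(\Delta+1)$ edge coloring of a fully dynamic $n$-vertex graph in $2^{O(\log^{0.99}n)}=n^{o(1)}$ expected amortized time per update, against an oblivious adversary. Earlier algorithms achieved $n^{o(1)}$ update time only when $\Delta=n^{o(1)}$, or with $\Delta/n^{o(1)}$ additional colors.

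At high degrees we do not search for augmenting chains. We decompose the graph into expanders and first decide only which colors each vertex uses in each expander. We then color each expander from these lists, by a nibble followed by an absorber: a planted switching network that removes the remaining errors without using an extra color.
\end{abstract}

\section{Introduction}

This paper gives a dynamic $(\Delta+1)$ edge-coloring algorithm whose update time is subpolynomial at all degrees. We begin with the background and the result, and then turn to related work.

\subsection{Context and our contribution}

Every simple graph of maximum degree $\Delta$ has a $(\Delta+1)$ edge coloring~\cite{Viz64}, and one can be computed in near-linear time~\cite{ABB}. Much less is known when edges are inserted and deleted. Vizing's proof colors a new edge in $O(n)$ time. Multi-step Vizing chains do so in $\poly(\Delta\log n)$ time~\cite{Ber,Chr,BCSZ}, which helps only for small $\Delta$.

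Most work therefore allows $(1+\varepsilon)\Delta$ colors. The update time went from $\poly(\log n,1/\varepsilon)$~\cite{DHZ,Chr} to $\poly(1/\varepsilon)$, first for large degrees~\cite{BCPS} and recently, by Ghaffari and Peng~\cite{GP}, for all $\Delta\ge\widetilde\Theta(1/\varepsilon^2)$. The polynomial dependence on $1/\varepsilon$ is common to all these bounds, and even $\Delta+\Delta^{1-\mu}$ colors were not known to admit fast updates~\cite{BCPSb}. Ghaffari and Peng open their paper by noting that subpolynomial update time for $\Delta+1$ colors is unknown outside the low-degree case. There is also an apparent obstacle: some partial colorings cannot be extended to one more edge without recoloring $\Omega(\Delta\log(n/\Delta))$ edges~\cite{CHL}.

\paragraph{Our main result.} We settle this problem for randomized algorithms.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given $n$ and $\Delta$, explicitly maintains a proper $(\Delta+1)$ edge coloring of a simple $n$-vertex graph of maximum degree at most $\Delta$ under edge insertions and deletions. Against an oblivious adversary, its expected amortized update time is $2^{O(\log^{0.99}n)}$, after $n\Delta\cdot2^{O(\log^{0.99}n)}$ expected preprocessing time.
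\end{theorem}

The number of colors is optimal in general, and the bound covers the number of recolored edges too. So the hard colorings of~\cite{CHL} can be avoided forever.

\paragraph{Our Method, and Technical Contributions.} There are three ingredients.
\begin{enumerate}
\item[(I)] \textbf{Balanced outlines.} We maintain which colors each vertex uses in each expander of a decomposition, so that each color is nearly balanced between the two sides of each expander. This takes $\log\Delta$ rounds of halving. In all but the last few rounds, the number of changes grows only by a factor $1+o(1/\log n)$.
\item[(II)] \textbf{Exact repair.} We cancel the remaining imbalance using only the one color that each vertex may miss. This includes the parity obstruction in near-cliques.
\item[(III)] \textbf{Dynamic absorbers.} We color an expander exactly from balanced pseudorandom lists, with no slack at any vertex.
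\end{enumerate}

\paragraph{Two comments.} \textbf{(A)} Unlike the bound of~\cite{GP}, ours is amortized. Polylogarithmic time, worst-case bounds and adaptive adversaries are not addressed here. \textbf{(B)} The exponent $0.99$ was chosen to make the parameters easy to compare, and the algorithm is not meant to be practical.

\subsection{Other Related Work}

\paragraph{Dynamic edge coloring.} With $2\Delta-1$ colors, $O(\log\Delta)$ deterministic update time is possible~\cite{BCHN}. For fixed $\varepsilon$, Christiansen~\cite{ChrD} maintains $(1+\varepsilon)\Delta$ colors deterministically in $n^{o(1)}$ time. Sadeh and Kaplan~\cite{SK} study recourse. As in~\cite{BCPS,GP}, we keep our random choices fixed over time and use degree splitting and the nibble~\cite{Rodl}. We do not use their theorems.

\paragraph{Designs.} Our outlines follow the idea of Hilton's amalgamations~\cite{Hil}. Reserving a structure that later removes a small error is the absorption method~\cite{RRS,Kee}, and our last step resembles the cover-down step of~\cite{GKLO}. Building switches out of edge-coloring constraints goes back to Holyer~\cite{Hol}.

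\paragraph{Balancing and routing.} Low-recourse orientations have been obtained from expanders~\cite{GGK} and from short cycles~\cite{EPS}, and splitting along short trails appears in~\cite{GHK}. Layered expander decompositions with small boundary appear in~\cite{GRST}. Our path sampler adapts the random-walk hierarchy of~\cite{GKS}. We also use random alternating walks~\cite{GKK}, random intermediate points~\cite{Val}, and Cantor's nonblocking network~\cite{Can}.

\section{Technical Overview}

Let $q=\Delta+1$. Every color class must be an almost perfect matching, which creates two kinds of constraints. In a bipartite region, a color must cover equally many vertices on the two sides. In an odd near-clique, each color must miss a vertex, and there are only just enough missing colors for this. We deal with these constraints first, and color most of the edges last.

\subsection{Outlines}

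Section~\ref{sec:dec} partitions the edges into expanders, called \emph{pieces}, and \emph{thin} edges. Vertices have ranks, and few thin edges lead upward from any vertex. An \emph{outline} colors the thin edges and gives each vertex a list of colors for each of its pieces. It ignores how edges are arranged within a piece, so a piece acts as a single node that imposes one linear constraint per color.

We compute an outline by repeated halving (Section~\ref{sec:out}). Each halving amounts to orienting short trails between pieces. There are $\log\Delta$ levels, so we cannot afford even a constant loss in recourse per level. On most levels we therefore orient at random and correct lazily, which leaves a moderate discrepancy. On the last $\log^{0.97}n$ levels we balance almost exactly. The two balancing procedures are in Section~\ref{sec:bal}.

\subsection{Repair}

Some pieces, the \emph{terminals}, contain almost all edges of their vertices. Such a piece has at least $(1-o(1))q$ vertices, each with a spare color. Every other piece has many edges leading downward, and we pass its imbalance along them to terminals (Section~\ref{sec:rep}). A bipartite terminal has about $q$ spare colors on each side and needs at most $0.92q$. A non-bipartite terminal needs one spare color for each color of the wrong parity. If it has only $q-j$ vertices, then, as the graph is simple, there are $\Omega(jq)$ ways out of it. We use them to randomize enough parities.

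\subsection{Coloring a piece}

A nibble colors almost all of a piece, and a greedy step moves the remaining errors to designated places (Section~\ref{sec:piece}). These errors sum to zero at each vertex and in each color. A path alternating between two colors carries one bit, and a three-colored 4-cycle acts as a switch. We plant a nonblocking network of such parts, which routes the errors so that they cancel. Routing changes the colors of the network but does not use it up.

\section{Preliminaries}

\paragraph{Parameters.} Write $\lv a=2^{\log^an}$. If $a<a'$, every fixed power of $\lv a$ is smaller than $\lv{a'}$. We use this without comment. A quantity is \emph{cheap} if it is $\lv{.99}^{O(1)}$. Christiansen's algorithm~\cite{Chr} maintains a $(1+\varepsilon)\Delta$ edge coloring in $O(\varepsilon^{-6}\log^6\Delta\log^9n)$ time per update with high probability. With $\varepsilon=1/\Delta$ it covers the case $q<\lv{.99}$, so we assume $q\ge\lv{.99}$. Set
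\begin{gather*}
\beta=\lv{.3}^{-1},\quad \nu=\lv{.4}^{-1},\quad \omega=\lv{.5}^{-1},\quad \phi=\lv{.9}^{-1},\quad \delta=\lv{.92}^{-1},\\
B=\lv{.93},\quad \epsilon=\lv{.95}^{-1},\quad \tau=\lv{.96},\quad s=\lv{.97},\quad d_0=\log^{10}n,
\end{gather*}
with $s$ and $d_0$ rounded to powers of two. All of these are $q^{\pm o(1)}$.

\paragraph{Stages.} The algorithm is a pipeline of stages, and no stage influences an earlier one. The input of a stage is thus independent of its own coins, and we analyze it for a fixed input sequence. We restart every $n^3$ updates. Statements about random objects hold with probability $1-n^{-C}$, for any constant $C$, at all times of such a phase. We usually leave this implicit. A stage is \emph{cheap} if its expected time per phase is a cheap multiple of $nq$ plus the number of changes to its input. We use standard scalar and matrix concentration inequalities~\cite{Tro}.

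\paragraph{Samples.} Many objects below are sampled by rejection, from a persistent seed, by reading random positions of arrays padded with blanks. We record which samples read each entry and recompute them when the entry changes. Every rejection step succeeds with probability $q^{-o(1)}$, so it multiplies the number of reads by only $q^{o(1)}$. The load bounds that we prove thus also show that each entry is read by a cheap expected number of samples.

\begin{fact}[\cite{SW}]\label{f:sw}
In $\widetilde O(m/\psi)$ time, one can partition an $m$-edge graph into clusters of conductance at least $\psi$, with degrees measured in the whole graph, leaving $O(\psi m\log^3m)$ edges between clusters. If a graph of conductance $\psi$ undergoes $i\le\psi m/10$ deletions, one can maintain in $\widetilde O(i/\psi^2)$ total time a growing \emph{pruned} set of volume at most $8i/\psi$ whose complement has conductance at least $\psi/6$.
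\end{fact}

A graph of maximum degree at most $q$ is a \emph{$\psi$-expander} if each set $S$ of at most half its vertices has at least $\psi q|S|$ outgoing edges. Fact~\ref{f:sw} applies to this notion, up to constants, after adding $q$ permanent loops at each vertex.

\begin{fact}[\cite{LSY}]\label{f:lsy}
For any integer $c\ge1$, in $O(500^cmn^{1/(c+1)})$ time one can partition all but $O(n)$ edges of an $n$-node, $m$-edge multigraph into cycles of length $O(\log n)^c$.
\end{fact}

\begin{fact}[\cite{Viz64,Viz65,Kow}]\label{f:deg}
A simple graph with maximum degree at most $d$ and an orientation of out-degree at most $d/4$ can be $d$-edge-colored in polynomial time.
\end{fact}

\begin{lemma}[Selection]\label{l:sel}
Suppose that \emph{requests} are present independently (possibly with probability one), and each has a distribution on sets of at most $\ell$ \emph{resources}. Let $\ell\lambda\le\log^{-5}n$. Suppose that each distribution uses any given resource with probability at most $\lambda$, and that the expected number of present requests using it, its \emph{load}, is at most $\lambda$. Let each present request draw $\log^2n$ samples. Then each has a sample disjoint from all samples of the others. It can also avoid a given set of resources that its distribution meets with probability at most $1/4$. All samples together use at most $\ell(\lambda|A|+1)\log^4n$ elements of any fixed set $A$.
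\end{lemma}
\begin{proof}
Fix a request. The samples of another request block at most $\ell\lambda\log^2n$ of its probability mass. The expected total blocked mass obeys the same bound. By Bernstein's inequality the blocked mass is at most $1/4$, so each sample succeeds with probability at least $1/2$. The last claim is again Bernstein's inequality.
\end{proof}

Each request \emph{selects} its first successful sample. Each resource lies in $\polylog$ samples, so selections are cheap to maintain.

The \emph{lazy walk} on a graph with degrees at most $D$ reads a uniform entry of an adjacency array of length $2D$ and stays put on a blank. Its transition matrix is symmetric.

\begin{lemma}[Paths]\label{l:path}
Let $H$ be a dynamic graph with $N\ge\sqrt q$ vertices, where $N$ varies by a factor $q^{o(1)}$. Suppose that its degrees are at most $D$, where $\log^2n\le D\le q^{o(1)}$, and that its Laplacian has spectral gap at least $\psi D$, where $\psi\ge q^{-o(1)}$. In cheap time per change, we can support sampling a walk of length at most $\ell=\lv{.6}/\psi$ between any given vertices. It consists of a lazy walk from each end and a middle part, which uses any given edge with probability at most $\ell/(ND)$.
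\end{lemma}
\begin{proof}
Let $b=\lv{.5}$, and let $k$ be maximal such that always $b^{k+1}\le N$. Give each vertex a random label in $[b]^k$. An \emph{$i$-class} consists of the vertices with given first $i$ digits. The $i$-classes have equal sizes up to $1\pm b^{-1/3}$.

We build graphs $H_0=H,H_1,\dots,H_k$, where $H_i$ is an expander on each $i$-class. Let $t_i$ be twice the time for the lazy walk on $H_i$ to come within $1\pm n^{-2}$ of uniform on a class. To build $H_{i+1}$, each vertex takes $D$ walks of length $t_i$ in $H_i$, conditioned on ending in its own $(i+1)$-class, and is joined to their ends. These ends are independent and nearly uniform, so $H_{i+1}$ has degrees $O(D)$ and gap $\Omega(D)$. Hence $t_0=O(\log n/\psi)$, and $t_i=O(\log n)$ for $i\ge1$.

The conditioning changes the law of the first half of a walk by at most a constant factor. The same holds for the second half, seen from its end. So each array entry of $H_i$ is used by $O(t_i)$ of these walks in expectation, and by $O(t_i\log n)$ with high probability. An edge of $H_{i+1}$ changes only if its old or new walk uses a changed entry. Length, congestion and number of changes are therefore all bounded by $\prod_iO(t_i\log n)\le\lv{.55}/\psi$.

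To join $u$ and $v$, walk from them for $t_0$ steps, to $u'$ and $v'$. From $u'$, walk in $H_0,H_1,\dots$ in turn, conditioning each walk on matching the next digit of $v'$, and the walk in $H_k$ on reaching $v'$. Since $u'$ and $v'$ are nearly uniform, this has the law of unconditioned walks from a uniform start, up to a constant factor. Each edge of $H_i$ is thus used with probability $O(t_i/(ND))$.
\end{proof}

\section{Pieces and Thin Edges}\label{sec:dec}

In this section, we maintain the decomposition on which all later stages operate.

Each vertex $v$ has two \emph{clones} $v^+,v^-$, with signs $\sigma(v^\pm)=\pm1$. A \emph{piece} $P$ is a bipartite graph between positive and negative clones whose edges are distinct edges of $G$. Its \emph{members} are the vertices with a clone in it. Put $\vol(P)=2|E(P)|$, and $p_x=\deg_P(x)/q$ for a member or clone $x$. A piece is \emph{plain} if each member has one clone in it, and \emph{folded} if at least half of its members have both.

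\begin{lemma}\label{l:dec}
A cheap stage maintains ranks $r(v)\in[h]$, where $h=O(\log^{.1}n)$, and a partition of the edges into pieces and \emph{thin} edges, with the following properties. A rank change counts as $q$ changes.
\begin{enumerate}
\item[(D1)] Each vertex $v$ has at most $\nu q$ \emph{up edges}, that is, thin edges to vertices of rank at least $r(v)$.
\item[(D2)] Each piece $P$ is a plain or folded $\phi^{O(1)}$-expander with $\vol(P)\ge\nu^3q^2/2$. It has a level $r(P)$. Each member is \emph{native} (of rank $r(P)$) or \emph{heavy} (of larger rank). No vertex is native to two pieces.
\item[(D3)] The number of up edges of native members, plus $q$ times the number of heavy members, is at most $\omega\,\vol(P)$.
\item[(D4)] Each piece is a \emph{terminal} or a \emph{non-terminal} for its whole life. Summing over members, $\sum p_v(1-p_v)\le2\beta\sum p_v$ for terminals, and $\sum p_v(1-p_v)\ge\frac\beta2\sum p_v$ for non-terminals.
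\item[(D5)] Call a folded terminal \emph{small} if its volume at creation is at most $2q^2$. Every vertex has $O(\nu q)$ thin edges to the members of any given small terminal.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V_j=\{v:r(v)\ge j\}$, and let $E_j$ be the edges inside $V_j$ that lie in no piece of level below $j$. Only odd levels have pieces. An edge of $E_j$ in no piece of level $j$ is \emph{loose at $j$}. When layer $j$ is built, $V_{j+1}$ is the set of vertices with more than $\nu q/2$ loose edges. Later, a vertex is promoted to $V_{j+1}$ once it has more than $\nu q$. The up edges of a vertex of rank $j$ are its loose edges at $j$, which gives (D1).

\emph{Building an odd layer.} Decompose $(V_j,E_j)$ into $\phi$-expanders. Edges between clusters are loose, and so are the edges of \emph{tiny} clusters, those of volume below $\nu^3q^2$. Any other cluster $U$ has Laplacian gap $\Omega(\phi^2q)$. Using the power method, minimize $\sum_{uv}(f_u+f_v)^2$ over unit vectors $f$ on $U$, up to an additive $\phi^{10}q$.
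\begin{itemize}
\item If we find a value at most $2\phi^{10}q$, then $|f|$ is within squared distance $O(\phi^8)$ of a constant vector. The signs of $f$ then give a bipartition violated by $O(\phi^8q|U|)$ edges. Deleting these and pruning gives a plain piece.
\item Otherwise the bipartite double cover of $U$ has gap at least $\phi^{10}q$. Represent each edge $uv$ by $u^+v^-$ or $v^+u^-$ at random. By the matrix Chernoff bound, this gives a folded piece with gap $\Omega(\phi^{10}q)$.
\end{itemize}
Put $\omega'=\lv{.6}^{-1}$. We \emph{dissolve} (make loose) each piece for which the quantity in (D3) exceeds $\omega'\vol(P)/2$. This affects no other piece of the layer.

Let $X$ be the set of loose edges outside tiny clusters. Before dissolving, $|X|=\widetilde O(\phi q|V_j|)$. Dissolving multiplies this by $O(1/(\nu\omega'))$, so $|X|\le\phi^{.9}q|V_j|$. Call a vertex \emph{large} if it has more than $\nu q/4$ edges inside a tiny cluster. Each tiny cluster has at most $4\nu^2q$ large vertices, and $V_{j+1}$ has $O(|X|/(\nu q))$ vertices that are not large. A vertex of $V_{j+2}$ has more than $\nu q/2$ edges in $E_{j+1}$. All but $4\nu^2q$ of them lie in $X$ or end at a vertex that is not large. Hence $|V_{j+2}|=O(|X|/(\nu^2q))\le\phi^{.8}|V_j|$.

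\emph{Updates.} New edges are loose. Deletions are handled by pruning, and pruned edges become loose. A piece is dissolved after $\phi^{30}q|U|$ deletions, or when its (D3) quantity exceeds $\omega'\vol(P)$. Put $n_j=n\phi^{(j-1)/4}$. If $|V_{j+2}|>n_{j+2}$ for an odd $j$, rebuild the layers from the smallest such $j$ upward. This gives the bound on $h$.

A deletion makes $\phi^{-O(1)}$ edges loose, amortized. A new loose edge at $j$ accounts for $(\nu\omega')^{-O(1)}$ further loose edges at $j$ and $j+1$, through dissolving and promotion. It causes no pruning. Over all layers these factors multiply to $\phi^{-O(1)}(\nu\omega')^{-O(h)}$, which is cheap. A rebuild from layer $j$ costs a cheap multiple of $qn_j$, and it follows $\Omega(\sqrt\phi\,n_j)$ promotions.

\emph{Terminals.} A piece is a terminal if $\sum p_v(1-p_v)\le\beta\sum p_v$ at creation. For (D5) we post-process each small terminal $P$. If a vertex $w$ of rank above $r(P)$ has $\nu q$ thin edges to native members $u$ with $u^-\in P$, we \emph{attach} $w$: each such edge is reported as the edge $w^+u^-$ of $P$. We detach $w$ when this number falls below $\nu q/2$. The amortized cost is cheap, and $P$ remains a $\phi^{O(1)}$-expander. At most $2\omega'\vol(P)/(\nu q)$ vertices are attached, which gives (D3). During the life of a piece the sums in (D4) change by $O(\omega)\vol(P)/q$. Finally, a small terminal has $O(\omega q)$ heavy members, and $O(\phi^{10}q)$ native members that have lost a clone to pruning. With (D1), this gives (D5).
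\end{proof}

A member of a terminal is a \emph{holder} if $p_v\ge0.6$, and is \emph{full} if $p_v\ge1-\sqrt\beta$. A vertex is a holder of at most one terminal. By (D4), full members carry all but an $O(\sqrt\beta)$ fraction of the volume. Since $G$ is simple, some full member has $(1-O(\sqrt\beta))q$ full neighbors. Consequently:
\begin{itemize}
\item each side of a plain terminal has $(1\pm o(1))\vol(P)/(2q)\ge(1-o(1))q$ holders;
\item a folded terminal has $(1\pm o(1))\vol(P)/q$ holders, of which at least $(1-O(\sqrt\beta))q$ are full.
\end{itemize}

\section{Dynamic Balancing}\label{sec:bal}

This section gives two procedures that orient a dynamic multigraph of polynomial size. The \emph{discrepancy} of a node is its out-degree minus its in-degree. Time and recourse are amortized per update.

\begin{lemma}[Exact balancer]\label{l:exact}
In cheap time and with recourse $\lv{.015}$, we can maintain a partition of the edges into directed trails of length at most $\lv{.015}$, each directed by an independent fair coin. Each node has discrepancy $O(\log n)$, and with probability $1-O(\log^{-3}n)$ it has discrepancy at most one in absolute value.
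\end{lemma}
\begin{proof}
Keep the edges in $O(\log n)$ buckets of doubling capacities, merged as in a binary counter. To build a bucket, repeat the following. If a node has degree at most a suitable constant, it \emph{owns} its edges and is removed. Otherwise, apply Fact~\ref{f:lsy} with $c=\lceil\log^{.01}n\rceil$ to remove half of the edges as cycles. When an edge of a cycle is deleted, reinsert the rest of the cycle.

Each node owns $O(\log n)$ edges. At each node, pair up all but at most one of the incident edges owned by others. This forms paths with at most two edges, and $O(\log n)$ of these paths end at any node. Pair up their ends at each node, and break each such pair independently with probability $\log^{-4}n$. The resulting trails have length $O(\log^5n)$. A node with no broken pair is an end of at most one trail.
\end{proof}

\begin{lemma}[Lazy balancer]\label{l:lazy}
Suppose that each edge has a uniform default orientation and is \emph{reserved} with probability $1/\tau$, independently among the edges present at any time. In cheap time, we can keep all discrepancies at most $\tau^{O(1)}$ by reversing only reserved edges. The set of reversed edges changes by $\polylog/\tau$ per update in expectation.
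\end{lemma}
\begin{proof}
Use buckets as above. Now a node of degree below $\tau^{11}$ owns its edges, and otherwise Fact~\ref{f:sw} with $\psi=\log^{-4}n$ removes half of the edges as expanders. Give each node of an expander as many permanent loops as its initial degree. Reinsert pruned edges, and reinsert a whole expander when its deletion budget runs out. Then each node lies in $\polylog$ expanders, each of minimum degree at least $\tau^{10}$. Each update causes $\polylog$ edge updates among them, and none of this depends on orientations or reservations. By the matrix Chernoff bound, the reserved edges of an expander approximate its Laplacian divided by $\tau$.

Put $\theta=\tau^2$ and fix an expander. After every $\theta$ edge updates at a node $v$, it \emph{reports} the discrepancy of its unreserved edges. Consecutive reports differ by $O(\tau\log n)$. Let $d(v)$ be the last report plus the current discrepancy of the reserved edges. It is within $\theta$ of the true discrepancy, so $d$ has average at most $\theta$ in absolute value.

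Suppose that, for an integer $|k|\le3$, the set $T=\{d\le k\theta\}$ has at least half of the volume and some node has $d\ge(k+1)\theta$. From that node, follow random outgoing reserved edges until reaching $T$. Erase loops and reverse the path. We do the same with signs and directions exchanged. When neither move applies, the volume-weighted median of $d$ lies in $(-3\theta,3\theta)$, since otherwise the average would exceed $\theta$ in absolute value. Then $|d|<4\theta$ everywhere.

These walks are short. Let $A$ be the adjacency matrix of the reserved edges and $D_{\rm out}$ their out-degree matrix. For $f$ vanishing on $T$,
\[
\langle f,(D_{\rm out}-A)f\rangle=\tfrac12\sum_{uv}(f_u-f_v)^2+\tfrac12\sum_v(\mathrm{out}(v)-\mathrm{in}(v))f_v^2 .
\]
By expansion, the first sum is at least $\sum_v\deg(v)f_v^2/(\tau\,\polylog)$. Outside $T$ we have $\mathrm{out}-\mathrm{in}\ge-O(\theta+\sqrt{\deg\cdot\log n})$, which is negligible against this. So the continuous-time walk killed at $T$ contracts the $D_{\rm out}$-weighted norm at rate $1/\polylog$, and it reaches $T$ in $\polylog$ steps.

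Let $\Phi=\sum_v\int_0^{|d(v)|}\min(t,5\theta)\,dt$. Each path lowers $\Phi$ by $\Omega(\theta)$. An update of a reserved edge raises it by $O(\theta)$, and a report by $O(\theta\tau\log n)$. This gives the recourse bound.

It remains to treat owned edges. The owner ignores them. The other endpoint treats all such edges together, with reports as above, and reverses suitable reserved ones while $|d|>4\theta$. If none is left, then $|d|=O(\theta)$ by concentration.
\end{proof}

We apply both lemmas to \emph{items}. An item has two ends, each at a node and each with a sign. Giving the item a value $\pm1$ adds this value, times the sign of the end, to the discrepancy of each end's node. Items with opposite signs are edges to be oriented. Items with equal signs form a second instance, as edges from a first copy of one node to a second copy of the other. The discrepancy of a node is then a signed sum of one term from the first instance and two from the second. With the exact balancer, the two instances contribute independent symmetric amounts with second moments at most $1+o(1)$ and $4+o(1)$.

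\section{Maintaining the Outline}\label{sec:out}

In this section, we decide which colors each vertex uses in each piece.

Each vertex has $q$ \emph{slots}: one for each incident edge, and at least one \emph{blank}. A slot is \emph{up} if it belongs to an up edge of that vertex. Each holder designates one blank as its \emph{spare} and counts it as a slot of one of its clones in its terminal. An \emph{outline} assigns the colors $[q]$ bijectively to the slots of each vertex, so that the two slots of each thin edge agree. For a clone $x$ in a piece $P$, its \emph{list} $L_x$ is the set of colors of its slots. The \emph{imbalance} of $P$ is
\[
b_P(c)=\sum_{x\in P}\sigma(x)\,[c\in L_x].
\]
Its average $\mu_P$ over the colors is zero for non-terminals.

\begin{theorem}\label{t:out}
A cheap stage maintains an outline. The colors are partitioned into \emph{cells} of size $s$, except for one smaller \emph{special} cell. Each cell has private coins. Which slots receive the colors of a cell depends on no private coins except its own and those of the special cell. Moreover:
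\begin{enumerate}
\item[(O1)] Fix a set $S_v$ of slots at each vertex, put $\pi_v=|S_v|/q$, and let $I_v(c)$ indicate that a slot of $S_v$ has color $c$. Over the private coins of the cell of $c$, $I_v(c)$ has mean $\pi_v\pm\epsilon$. Let $M_v$ be positive semidefinite matrices of polynomial dimension, independent of these coins, with $\|M_v\|\le q^{-1/2}$ and $\|\sum M_v\|\le1$. Then $\|\sum_v(I_v(c)-\pi_v)M_v\|\le\epsilon$.
\item[(O2)] Clones $x,y$ of distinct vertices in a piece satisfy $|L_x\cap L_y|\ge p_xp_yq/\polylog$.
\item[(O3)] Always $|b_P(c)-\mu_P|\le(1+\sqrt{\vol(P)}/q)\,\polylog$. For plain terminals,
\[\textstyle\sum_c|b_P(c)-\mu_P|\le1.83q+o(\vol(P)/q).\]
\end{enumerate}
\end{theorem}

We can apply (O1) repeatedly, treating a special color last. So it extends, with error $4\epsilon$, to products of up to four indicators whose colors lie in distinct cells.

\subsection{The Static Algorithm}

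A \emph{class} of size $d$ consists of $d$ slots at each vertex and contains both or neither of the slots of each thin edge. A \emph{run} starts from a class whose size is a power of two, at least $q/3$, and halves it recursively into single colors. Its classes of size $s$ are cells, and the coins used below a cell are the private coins of that cell. Its classes of size $d_0$ are \emph{bricks}.

To halve a class, we pair up the slots at each vertex. The pairs and the thin edges form \emph{trails}. Paired slots must go to different children, and the two slots of an edge to the same child. This leaves two choices for each trail. We regard an open trail as an item whose nodes are the pieces containing its end slots. (An end at a blank outside all pieces gets a node of its own.) With the natural signs, the discrepancy of $P$ is the difference between its signed numbers of slots in the two children.

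\paragraph{Classes of size $d>d_0$.} We will see that each vertex has at most $d/4$ up slots. It arranges its slots in positions $1,\dots,d$, uniformly subject to up slots taking even positions, and pairs position $2i-1$ with $2i$. No two up slots are paired. So each trail descends in both directions from its \emph{top}, which is a pair without an up slot or an edge between equal ranks, and it has length $O(h)$. The coins of a trail are stored with the position or edge that is its top.

If $d>s$, we use the lazy balancer. Otherwise, we give each trail one of $\log^4n$ random \emph{labels} and use an independent exact balancer for each label.

\paragraph{Classes of size $d\le d_0$.} In a brick, we color each component of thin edges with the brick's colors by Fact~\ref{f:deg}. The other slots receive the remaining colors. To halve a class inside the brick, match the first half of its colors with the second half, and pair slots with matched colors. The trails are now Kempe paths and cycles, and we choose whether to exchange the two colors on each. Each cycle flips a coin. The paths of the whole class receive one of two random labels and go to an exact balancer for that label.

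\paragraph{Arbitrary $q$.} Let $Q\in(q/3,2q/3]$ be a power of two. We first \emph{pick} a class of size $Q$. Each thin edge between equal ranks is picked independently with probability $Q/q$. Then, in order of decreasing rank, each vertex completes its picked up slots to $Q$ slots by a uniform subset of its other slots. We perform a run on this class and keep $q-Q$ or $q-2Q$ of its colors, whichever lies in $[0,Q)$. We keep whole cells and a part of one more, which is the special cell. All other slots form a class of size $Q$ or $2Q$, on which we perform a second run.

\subsection{Analysis}

\paragraph{Slots of one vertex.} Fix the sets $S_v$. The up edges of a vertex go to distinct neighbors. By induction from the top rank, $|S_v|Q/q\pm q^{2/3}$ slots of $S_v$ are picked. In a lazy halving, a trail contains at most two pairs of $v$. The default choices are independent, and $O(d/\tau)$ trails through $v$ are reserved. So the fraction of slots lying in $S_v$ changes by $O(\sqrt{\log n/d}+1/\tau)$. Summing over the levels of both runs,
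\begin{equation}\label{e:cell}
\text{each cell of a run contains $(\pi_v\pm\epsilon/2)s$ slots of $S_v$.}
\end{equation}
In particular, a vertex has at most $2\nu s$ up slots in a cell. In a halving with $\log^4n$ labels, each label has $O(d/\log^4n)$ slots of $v$, and the labels are independent and symmetric. So the fraction of up slots changes by $O(\log^{-1.5}n)$ per level, and it stays below $1/4$ down to the bricks.

\begin{lemma}\label{l:joint}
Fix a cell, a brick below it, and a set $F$ of $j\le\log^{.8}n$ thin edges and non-thin slots of the cell. Then $F$ lands in that brick with probability between $\frac12(d_0/s)^j$ and $2(d_0/s)^j$. Moreover, no brick contains a path of $j_0=\lceil\log^{.75}n\rceil$ thin edges.
\end{lemma}
\begin{proof}
At one level, expose the trails through $F$ and their labels, one at a time. Each of the $O(jh)$ exposed pairs meets a further element of $F$ with conditional probability $O(j/d)$. Each label repeats an earlier one with probability at most $j/\log^4n$. If these coincidences occur $K$ times, then $F$ goes to a given child with probability at most $2^{K-j}$, and exactly $2^{-j}$ if $K=0$. The probability is thus $2^{-j}(1\pm O(j^2/\log^4n))$. Multiply over the levels.

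Among any $h$ consecutive steps of a thin path, one follows an up edge. So a cell has at most $(2s)^{j_0}(2\nu)^{\lfloor j_0/h\rfloor}$ such paths from a given vertex. The expected number in a brick is at most $2(2d_0)^{j_0}(2\nu)^{\lfloor j_0/h\rfloor}=2^{-\Omega(\log^{1.05}n)}$.
\end{proof}

Hence the thin components of a brick have at most $d_0^{j_0}\le\lv{.76}$ vertices, and all trails have length $\polylog$.

\paragraph{Proof of (O1).} Consider a halving of a class of size $d\le s$. Its trails form groups $g$, each with $q^{o(1)}$ pairs, that are flipped by independent coins. Let $f_v$ be the fraction of the slots of $v$ in the class that lie in $S_v$. Passing to a child changes $\sum f_vM_v$ by $\sum_g\pm B_g$, where
\[
-\bar B_g\preceq B_g\preceq\bar B_g,\qquad \bar B_g=\frac1d\sum_{\text{pairs in }g}M_v .
\]
Here $M_v$ is taken at the vertex of the pair. Thus $\sum B_g^2\preceq\sum\|\bar B_g\|\bar B_g\preceq q^{-1/2+o(1)}I$, and by the matrix Hoeffding bound the change has norm at most $q^{-1/5}$. Likewise each $f_v$ is a martingale. Now use~\eqref{e:cell}.

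\paragraph{Proof of (O2).} Fix a cell of the second run, a color $c$ in it, and one slot of each of $x$ and $y$ in it. Both slots reach the brick of $c$ with probability at least $\frac12(d_0/s)^2$. The probability that they do so and lie in the same thin component is at most $\sum_{i<j_0}2s^{i-1}(d_0/s)^{i+2}$, which is negligible in comparison. Slots in different components lie on different trails, which have different labels with probability $1/2$. So at each further level, both slots follow $c$ with probability at least $1/8$. Summing over slots and colors, the cell contains $\Omega(sp_xp_y/d_0)$ common colors in expectation. These cells are conditionally independent, so the total is concentrated.

\paragraph{Proof of (O3).} We first bound the error made in picking. Put $Z_z=[z\text{ is picked}]-Q/q$ for a slot $z$. Define $g$ on the slots that are not up, in order of increasing rank. Let $g=\pm1$ on the slots of $P$, according to their sign. Let $g=-\bar g(w)$ on a thin edge down to $w$, where $\bar g(w)$ is the average of $g$ at $w$. Let $g=0$ otherwise. The $Z_z$ sum to zero at each vertex, so the error in the signed number of picked slots of $P$ equals
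\[
\sum_v\ \sum_{z\text{ at }v\text{, not up}}(g(z)-\bar g(v))Z_z\;-\sum_{\text{thin }uv,\ r(u)=r(v)}(\bar g(u)+\bar g(v))Z_{uv}.
\]
This is a martingale in the order of picking. By (D1), the sum of $g^2$ over thin slots is at most $2\nu\sum g^2$, so it is $O(\nu\,\vol(P))$. The squared coefficients therefore sum to $O(\vol(P))$. For a plain terminal they sum to $O(\beta\,\vol(P))$, by (D4). By Bernstein's inequality, which also holds for sampling without replacement, the error is $O(\sqrt{\vol(P)\log n})$ in general. For a plain terminal it is $O(\sqrt{\beta\,\vol(P)\log n})=o(\vol(P)/q)$.

Within a run, $b_P(c)$ differs from the average of the run by $\sum\pm\xi_d/d$, where $\xi_d$ is the discrepancy in halving the class of size $d$ that contains $c$. Lazy levels contribute $\tau^{O(1)}/s=o(1)$. Levels with $\log^4n$ labels contribute $O(\log^5n/d_0)=o(1)$. For $d\le d_0$, the $\xi_d$ are martingale differences of size $O(\log n)$ and second moment at most $2(1+4)+o(1)$. Their contribution has second moment at most $(10+o(1))\sum_{i\ge1}4^{-i}=10/3+o(1)$, and $\sqrt{10/3}<1.83$. Summed over the colors, it is concentrated by the independence of the cells. Finally, the total of the second run is off by at most the picking error plus $o(q)$, since we keep whole cells and at most $s$ further colors. This proves (O3).

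\subsection{Maintaining the Transcript}

Picking is maintained with persistent random orders on the slots. A change spreads only downward, by a constant factor per rank.

The arrangements are maintained as follows. A slot that is not up replaces another such slot in place. An arriving up slot is exchanged with a uniform even position that holds no up slot. The replacement of a departing up slot is exchanged with a uniform position that holds no up slot, possibly its own. These rules preserve the uniform distribution. A rank change is treated as replacing the vertex and its edges.

The main point is the recourse of the lazy levels. Let $W=\log^4n$. The \emph{cost} of a change to a class is $W^{r(v)}$ for each slot that leaves the class at a vertex $v$, plus $W^{r+1/2}$ for each arriving or departing edge between two vertices of rank $r$. Let $C$ be the cost of a change to a class, and $C'$ the total cost of the resulting changes to its two children.

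A slot of $v$ that stays in the class changes child for one of two reasons. The first is that an up slot of $v$ arrived, departed or changed child. Each such event moves $O(1)$ slots of $v$, and it is counted in $C'$ with a weight at least $\sqrt W$ times larger. The second is that the balancer started or stopped reversing a trail. The balancer receives $O(C)$ item updates, and a reversal costs $O(hW^{h+1})$. By Lemma~\ref{l:lazy}, in amortized expectation,
\[
C'\le C+O(W^{-1/2})\,C'+C\,W^{h+1}\polylog/\tau .
\]
So $C'\le(1+O(\log^{-2}n))C$, and all lazy levels together lose a constant factor.

Each of the $\log s$ remaining levels multiplies the number of changes by $\lv{.015}^{O(1)}$, for a total of $2^{O(\log^{.985}n)}$. Recoloring a component of a brick from scratch is cheap. This completes the proof of Theorem~\ref{t:out}.

\section{Repairing the Outline}\label{sec:rep}

In this section, we make every piece exactly balanced. Each pair consisting of a clone and a color is independently \emph{marked} with probability $\delta$. Marked list entries are needed in Section~\ref{sec:piece}, so we must leave them alone.

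\begin{theorem}\label{t:rep}
A cheap stage maintains colors for the thin edges and lists $L'_x$ with the following properties.
\begin{enumerate}
\item[(R1)] At each vertex, the colors of its thin edges and the lists of its clones are all disjoint, and $|L'_x|=\deg_P(x)$.
\item[(R2)] Each piece has imbalance zero in each color.
\item[(R3)] $L'_x$ contains all marked colors of $L_x$. The two lists differ in at most $q^{.9}$ colors. For each color, they differ at no more than $q^{.9}$ neighbors of any clone.
\end{enumerate}
\end{theorem}

\subsection{Passing Changes Downward}

A slot is \emph{movable} if it is neither up nor a marked list entry. We define two mutually recursive random procedures.

$\Vacate(v,a,b)$ is called when color $b$ has become free at $v$ and we need color $a$, which is held by a movable slot. It chooses a color $c$. The slot of color $a$ receives $c$, and the slot of color $c$ receives $b$. Each of these two recolorings, say from $c_1$ to $c_2$, is then \emph{propagated}:
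\begin{itemize}
\item for a blank or a slot of a terminal, do nothing;
\item for a thin edge down to $w$, call $\Vacate(w,c_2,c_1)$;
\item for a slot of a non-terminal $P$, call $\Cancel$ on the resulting change of $b_P$.
\end{itemize}

$\Cancel$ is given a non-terminal $P$ and a change $e_a-e_b$ of $b_P$, with $a$ and $b$ in distinct cells. It chooses a uniform \emph{exit}. This is a native member $v$ with $p_v\le1-\beta/10$ that has a movable slot of $P$ whose recoloring cancels the change: from $a$ to $b$ at $v^+$, or from $b$ to $a$ at $v^-$. The new color must be held by a movable slot outside $P$. The procedure recolors the slot of $P$ without propagation. It then calls $\Vacate$ at $v$, allowing only slots outside $P$.

In $\Vacate$, the color $c$ is uniform subject to four conditions. Its slot is movable and allowed. Its cell contains neither $a$ nor $b$. The resulting $\Vacate$ calls find the colors they need on movable slots. No slot is used twice in the recursion.

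By (D1), and by (O1) applied to the up slots of the lower neighbors of $v$, these conditions exclude only $O(\nu q)$ allowed colors. So there are $\Omega(\beta q)$ choices for $c$. By (D3), (D4) and the two-color form of (O1), there are $\Omega(\beta\,\vol(P)/q)$ exits. Every second recursive call lowers the rank, so a recursion tree uses $2^{O(h)}$ slots. Each of these slots is determined injectively by the last random choice before it. A tree therefore uses any given slot with probability $q^{-1+o(1)}$.

We issue two kinds of requests, all sampled with respect to the outline of Theorem~\ref{t:out}.

\paragraph{Cancellations.} For each non-terminal, write $b_P$ as a minimal sum of terms $e_a-e_b$. Split each term through a random color in a third cell, and request $\Cancel$ on both halves. By (O3) and (D2), at most $\nu^{-4}\vol(P)/q^2$ of these requests name any given color.

\paragraph{Toggles.} The \emph{sites} of a small terminal $P$ are:
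\begin{enumerate}
\item[(1)] at a full member, each slot of another piece and each blank other than the spare;
\item[(2)] each thin edge between a full member and a vertex $w$ that is not a holder of $P$;
\item[(3)] each slot of $P$ at a member $w$ that is not a holder.
\end{enumerate}
Each site is activated independently with probability $\log^{10}n/q$. We drop a site that is a marked list entry or is activated for two terminals.

An active site of color $a$ requests the following. It receives a random color $b$ from another cell. In cases (1) and (2), the full member's slot of color $b$, which must be a movable slot of $P$, receives $a$. In case (1) we propagate the recoloring of the site. In cases (2) and (3) we call $\Vacate(w,b,a)$, allowing only slots outside $P$.

Throughout this request, thin edges to members of $P$ count as immovable, and members of $P$ are not exits. By (D5) and (D3), this does not affect the counts above, and there are at least $q/4$ choices for $b$. So the only effect of the request on $P$ is to change the parities of $b_P(a)$ and $b_P(b)$.

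\begin{lemma}\label{l:load}
Take one sample of each request. For some $\rho=\nu^{-O(1)}/q$, each slot is used at most $\rho$ times in expectation. The expected number of recolored slots of a plain terminal $P$ is $O(\beta\,\polylog)\,\vol(P)/q$.
\end{lemma}
\begin{proof}
We bound the expected number of propagated recolorings of a given slot to a given color by $\rho'/q$, in order of decreasing rank. Suppose that this holds for the earlier steps.

Thin edges cause $O(\rho')$ calls of $\Vacate$ at $v$ that name a given color: at most $q$ edges can receive this color, and one edge currently has it. Similarly, $O(\rho'\vol(P)/q)$ calls of $\Cancel$ at $P$ name a given color, because $O(\vol(P)/q)$ slots of $P$ have it, by (O1). Each call chooses a given exit with probability $O(q/(\beta\,\vol(P)))$. Each $\Vacate$ chooses a given $c$ with probability $O(1/(\beta q))$.

So $\rho'$ grows by a factor $O(\beta^{-2})$ in each of $O(h)$ steps. The requests themselves contribute at most $\nu^{-4}/q$. Since $\beta^{-O(h)}=\nu^{-O(1)}$, the first claim follows.

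A native member of a terminal is never an exit. Apart from the first steps of toggles, $\Vacate$ is therefore called at members of $P$ only through up edges or at heavy members. By (D3), there are $O(\rho\omega\,\vol(P))\le\beta\,\vol(P)/q$ such calls.

Consider the first step of a toggle of another terminal at a member $v$ of $P$. Either its site is one of the $q(1-p_v)$ slots outside $P$, and it recolors a slot of $P$ with probability $O(p_v)$. Or its site is a slot of $P$, and then $p_v\le\sqrt\beta$. The expected total is at most $\polylog\cdot\sum p_v(1-p_v)$, and (D4) applies.
\end{proof}

By Lemma~\ref{l:sel} we select disjoint trees for all requests, avoiding the other active sites. We execute every cancellation. We execute each toggle with probability $1/2$, by an independent coin. All non-terminals are now balanced. From here on, $b_P$ denotes the imbalance after these changes.

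\begin{lemma}\label{l:par}
In a folded terminal, the number of colors with odd $b_P(c)$ is at most the number of holders.
\end{lemma}
\begin{proof}
Suppose that there are $q-j$ holders with $j\ge1$. Then $P$ is small and $j=O(\sqrt\beta\,q)$. A full member has $q-1$ slots other than its spare. As $G$ is simple, at most $q-j-1$ of them are edges to holders. Each of the others gives a site. (An edge of $P$ gives the site at its other end.) So there are at least $jq/2$ sites, and at least $j\log^9n$ are active.

Consider $j\log^9n$ of these. They draw fewer than $q$ samples in total, so each color occurs as $b$ in $O(\log n)$ samples. The selected vectors $e_a+e_b$ therefore have rank at least $j\log^7n$ over $\mathbb F_2$. The coins of these toggles affect nothing else in $P$. So $j\log^7n$ of the parities are independent and uniform, and at least $j$ are even.
\end{proof}

\subsection{Choosing the Missing Colors}

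Each holder must now delete one color, to account for its spare. We first choose these colors as a multiset of \emph{tokens}.

In a plain terminal, the numbers of holders on the two sides differ by $\sum_cb_P(c)$. Assume by symmetry that $\mu_P\ge0$. By (O3) and Lemma~\ref{l:load},
\[
\sum_c\max(0,-b_P(c))\le\tfrac12\sum_c|b_P(c)-\mu_P|\le0.915q+o(\vol(P)/q).
\]
This is at most $0.92$ times the number of negative holders. Put $|b_P(c)|$ tokens of color $c$ on the side given by the sign of $b_P(c)$. Then pad both sides with the same multiset of uniformly random colors, until there is one token per holder.

In a folded terminal, take one token for each color with odd $b_P(c)$, and pad with pairs of equal random colors. This is possible by Lemma~\ref{l:par}, since $\sum_cb_P(c)$ has the parity of the number of holders. In both cases each color makes up a $q^{-1+o(1)}$ fraction of the tokens.

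A holder \emph{accepts} a color if it lies on one of its slots in $P$ that is unmarked and so far unchanged. By (O1) and (D4), each color is accepted by all but an $O(\beta)$ fraction of the holders. Each holder accepts at least $0.59q$ colors, and hence a constant fraction of the tokens. Indeed, either $5\%$ of the tokens are random, or the tokens have at least $0.9q$ distinct colors.

Maintain a uniformly random bijection between holders and tokens, on each side in the plain case. An $O(\beta)$ fraction of the pairs $(v,c)$ is rejected. Each rejected pair requests a uniform accepted pair $(v',c')$ such that $v$ accepts $c'$ and $v'$ accepts $c$. A constant fraction of the pairs qualify, so the load is $O(\beta)$. Select by Lemma~\ref{l:sel} and exchange the tokens. Each holder then deletes its token. Plain terminals are now balanced.

In a folded terminal, a token may have been deleted from the clone without the spare. In that case we move a random unmarked, unchanged color to this clone from the other one. Now all lists have the right size. Each $b_P(c)$ is even and at most $q^{-1+o(1)}\vol(P)/q$ in absolute value, and these numbers sum to zero.

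Write $b_P/2$ as a minimal sum of terms $e_a-e_b$, and split each through a random color as before. Each resulting term $e_a-e_b$ requests a uniform member with $a$ at $v^+$ and $b$ at $v^-$, both unmarked and unchanged, and exchanges these two colors. By (O1), a $\phi^{O(1)}$ fraction of the members qualify. The load is $q^{-1+o(1)}$, so Lemma~\ref{l:sel} applies once more.

This proves (R1) and (R2). In every step, each slot has probability $q^{-1+o(1)}$ of being used. So (R3) follows from Chernoff bounds and the last claim of Lemma~\ref{l:sel}. Each change of the input changes $O(1)$ terms and tokens, and all other objects are samples. The stage is therefore cheap, and Theorem~\ref{t:rep} is proved.

\section{Coloring a Piece}\label{sec:piece}

In this section, we prove the following.

\begin{theorem}\label{t:piece}
A cheap stage maintains, for each piece $P$, a proper edge coloring in which the edges at each clone $x$ use exactly the colors $L'_x$.
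\end{theorem}

Fix $P$. From now on its clones are called vertices, and $N$ is their number. An \emph{entry} is a pair $(x,c)$ with $c$ in the list of $x$. We have $p_x\ge\phi^{O(1)}$. In weights, we use a value of $p_x$ that is refreshed only when it drifts by a factor $1+\epsilon$. A refresh counts as replacing all edges and entries of $x$, which is cheap after amortization. Put $\xi=\epsilon^{1/40}$. The letter $K$ stands for $\delta^{-O(1)}$, with a constant that may grow from line to line. Note that $K^{O(1)}\ll B$ and $B^{O(1)}\ll1/\xi$.

\subsection{Random Choices}

Partition the colors into $2^k$ \emph{blocks} of size $\Theta(B)$, indexed by the vertices of a hypercube. We need distinct colors in the same or adjacent blocks to lie in distinct cells. To achieve this, list the even hypercube vertices and then the odd ones, each in lexicographic order. Deal the colors out cyclically, one cell after another. Two positions at cyclic distance at most $s$ then either have equal parity or differ in their first two coordinates.

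Each marked pair is independently an \emph{input} with probability $1/B$, a \emph{potential sink} with probability $1/B$, and \emph{free} otherwise. By (O1) and the independence of cells, each vertex has at least $B/K$ free entries of $L$ in each block. It has $O(\log n)$ inputs and potential sinks there.

Each edge receives a random block and one of four random types: \emph{wire}, \emph{fill}, \emph{special} and \emph{dock}. An edge of dock type picks a random color of its block. It becomes a \emph{dock} with this default color if the color is in both lists $L$, is a potential sink at both ends, and is picked by no adjacent edge. Its two entries are then \emph{sinks}. By (O2), each edge is a dock with probability at least $B^{-3}$.

\begin{lemma}\label{l:res}
Let $\Lambda$ be a set of at most four colors in distinct cells. Let $W_\Lambda$ be the set of vertices at which all colors of $\Lambda$ are free entries of $L$. Each vertex has at least $q/K$ neighbors in $W_\Lambda$. With edge weights $(p_xp_y)^{-|\Lambda|}$, the graph $P[W_\Lambda]$ has normalized spectral gap $\phi^{O(1)}$. If $|\Lambda|=1$, its weighted degrees agree up to $1\pm\epsilon K$, and its two sides differ in size by at most $\epsilon KN$. The same holds with ``marked'' or ``unmarked'' in place of ``free''.
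\end{lemma}
\begin{proof}
Let $A$ be the normalized adjacency matrix of $P$. Let $\Omega$ be diagonal, with $\Omega_x=[x\in W_\Lambda]/(\pi p_x)^{|\Lambda|}$, where $\pi$ is the probability of the relevant mark. Apply (O1) for the lists and then Chernoff bounds for the marks. Scalar weights give $\sum_{y\sim x}\Omega_y=(1\pm\epsilon K)\deg(x)$, and they also give the claim on the sides. The matrices $Ae_xe_x^{\mathsf T}A$ have norm $q^{-1+o(1)}$, and they give $\|A\Omega A-A^2\|\le\epsilon K$.

Up to an error $\epsilon K$, the normalized adjacency matrix of the weighted graph is $M=\Omega^{1/2}A\Omega^{1/2}$. Now $M^2$ is within $\epsilon K$ of $\Omega^{1/2}A^2\Omega^{1/2}$. The latter has the same nonzero eigenvalues as $A\Omega A$, which is within $\epsilon K$ of $A^2$. So $M$ inherits the gap of $A$.
\end{proof}

\subsection{The Absorber}

\begin{lemma}\label{l:abs}
We can cheaply maintain a properly colored subgraph of wire edges that, in its default coloring, covers all inputs of $L$, some free entries, and nothing else. Suppose we are given a dynamic set of inputs to \emph{release} and of sinks to \emph{cover}. Suppose that the two sets have equal size at each vertex and equal signed size in each color, and that each color occurs at most $\sqrt\xi N$ times. Then we can cheaply maintain a recoloring of the subgraph that releases and covers these entries and otherwise covers the same entries.
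\end{lemma}

We first build an abstract bipartite multigraph and then embed it. Each abstract edge has a list of two or three colors and a default color. Besides the vertices of $P$, there are \emph{virtual} vertices. Each has a palette of at most four colors, all of which must appear exactly once on its edges.

\paragraph{Gates.} At each vertex $x$ we build a digraph. Its nodes are the inputs, the sinks and some \emph{scratch} nodes. Each scratch node has its own free entry in a prescribed block.

For each ordered pair $(i,j)$ of adjacent blocks, there are $M=\polylog$ \emph{departure} nodes in block $i$. Each has a single arc to its own \emph{arrival} node in block $j$. Within a block, each input and each arrival node is the root of a binary tree of scratch nodes that leads to all sinks and departure nodes of the block. There are $\polylog$ nodes per block.

Each node other than a sink has a \emph{gate}: an abstract edge at $x$ whose list consists of the node's color, which is the default, and the colors of its one or two successors. Suppose we have disjoint paths from the released inputs to the sinks to be covered, possibly together with cycles. Giving each gate on them the color of the next node has exactly the desired effect at $x$.

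The other end of a gate with default $c$ is a virtual vertex whose palette is the gate's list. For each successor color $c'$, this vertex has a \emph{signal} edge with list $\{c,c'\}$ and default $c'$. The signal takes color $c$ exactly when the gate takes $c'$. In general, a signal at a vertex $g$ that leaves its default has \emph{charge} $\sigma(g)(e_{\rm new}-e_{\rm default})$. The charges of the gates of $x$ sum to $\sigma(x)$ times the covered colors minus the released colors. By hypothesis, all charges together sum to zero.

\paragraph{Choosing the paths.} We want an integer flow $w_x$ on the hypercube, from the blocks of the released inputs of $x$ to the blocks of its covered sinks, with $|w_x|\le M$ and
\begin{equation}\label{e:zero}
\sum_x\sigma(x)w_x=0 .
\end{equation}
Such a flow gives the disjoint paths, by matching arriving and departing units inside each block.

Let $Z(x,i)$ be $\sigma(x)$ times the number of released inputs minus covered sinks of $x$ in block $i$. Its rows and columns sum to zero. Pairing positive with negative units in each column writes $Z$ as a sum of terms $(e_x-e_y)\otimes e_i$, which we view as arcs $xy$ with label $i$. These arcs form closed trails. Store each trail at the leaves of a 2--3 tree, and give each internal node a uniformly random block as its label.

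A tree node spans a subtrail from some $x$ to some $y$, and $x=y$ at the root. So, by telescoping,
\[
Z=\sum_{\text{non-root nodes}}(e_x-e_y)\otimes(e_i-e_j),
\]
where $i$ is the label of the node and $j$ is that of its parent. For each term, add the bit-fixing path from $i$ to $j$ to $\sigma(x)w_x$ and subtract it from $\sigma(y)w_y$. This gives~\eqref{e:zero}.

Each end of an arc is an end of $O(\log n)$ subtrails. Each path has a uniform target, and each random label occurs in at most four terms. By symmetry of the hypercube and a Chernoff bound, $|w_x|\le\polylog$. In the same way, at most $\xi^{1/3}N$ gates in any block leave their defaults, summed over all $x$. A change to $Z$ causes $O(1)$ splits and joins of trees per unit, and so changes $O(\log n)$ terms.

\paragraph{Junctions.} Fix a \emph{hub} color in each block. The \emph{hub graph} joins each hub to the other colors of its block and to the hubs of adjacent blocks. Every other pair $\{a,b\}$ of colors in the same or adjacent blocks closes a cycle of length three or four through their hubs.

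For each direction of this cycle we add $\xi^{1/3}N$ \emph{junctions}. A junction is a virtual vertex whose palette is the cycle $c_1,\dots,c_t$, with signals that have lists $\{c_i,c_{i+1}\}$ and defaults $c_i$. We may rotate all its signals at once.

Regard the charges as a circulation on the pairs of colors. By rotating junctions we cancel the net charge on every pair outside the hub graph. What remains is a circulation on the hub graph. It vanishes on edges to non-hubs, which are leaves. It vanishes between hubs by~\eqref{e:zero}. Thus \emph{for each pair $\{a,b\}$, the signals with list $\{a,b\}$ have total charge zero.}

\paragraph{Switching networks.} It remains to attach the other ends of these signals. Let $z$ be the first color after $a$ in its block, cyclically, that differs from $b$. A \emph{switch} is a 4-cycle of virtual vertices, with palettes and lists $\{a,b,z\}$. Each of its vertices has one pendant edge with list $\{a,b\}$ and default $a$.

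A switch can be colored whenever equally many pendant edges have color $b$ on its two sides. If all four pendant edges agree, the cycle alternates between the other two colors. Otherwise, the edge joining the two vertices with pendant color $b$ gets $a$, the opposite edge gets $b$, and the other two get $z$.

So in a network of switches, entered on their positive sides, any family of edge-disjoint paths from entrances to exits can be colored $b$. Unused pendant edges end at virtual vertices with palette $\{a\}$. Signals with charge $e_a-e_b$ are attached to entrances, and the others to exits. If a signal has default $b$, we insert a virtual vertex with palette $\{a,b\}$, which also makes the sides agree.

We use Cantor's network~\cite{Can}. It consists of $C\log n$ copies of the Bene\v s network, with each entrance and exit joined to its copies by a binary tree. A random path from an idle entrance to an idle exit is blocked at each stage with probability $O(1/(C\log n))$, whatever the existing paths. Equally many entrances and exits are active. So we can pair them arbitrarily and maintain disjoint paths in $\polylog$ expected time per change. This completes the abstract absorber.

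\paragraph{Embedding.} We make four rounds of selections by Lemma~\ref{l:sel}. The resources are free entries and wire edges, and each round avoids the earlier ones.
\begin{enumerate}
\item Each scratch node selects a uniform free entry of its vertex in its block.
\item Each virtual vertex with palette $\Lambda$ selects a uniform \emph{host} in $W_\Lambda$ on its own side.
\item Each end of an abstract edge with list $\Lambda$ selects a \emph{relay}. This is a uniform neighbor in $W_\Lambda$ of its vertex or host, joined to it by a wire edge of the block of $\min\Lambda$.
\item For each abstract edge with default $c$, and each other color $c'$ in its list, we select a path between its two relays. It lies in the graph $H_{cc'}$ formed on $W_{\{c,c'\}}$ by the wire edges of the block of $\min(c,c')$, and it is sampled by Lemma~\ref{l:path}.
\end{enumerate}
Suppose that the abstract edge has color $c^*$. Both edges to its relays get $c^*$. The path for $c'$ alternates between $c$ and $c'$. It starts with $c$ if $c^*=c'$, and with $c'$ otherwise. The relays lie on opposite sides, so the path ends with the color it starts with. Each relay then sees each color of the list once, and each inner vertex of a path sees its two colors.

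We claim that all loads are at most $K/B$. By Lemma~\ref{l:res} and the matrix Chernoff bound, there are at least $B/K$ choices for each relay, and $H_{cc'}$ has degrees $O(B)$ and Laplacian gap at least $B/K$. So paths have length at most $K$.

Average first over all earlier choices. A given vertex has a node of a given color with probability at most $K/B$, and an arc on a given pair with probability at most $K/B^2$. So networks with $KN/B^2$ switches suffice; the junctions are negligible. Each color occurs in $O(B\log n)$ networks, and hence in at most $KN/B$ palettes. Hosts are uniform in sets of size at least $N/K$. A vertex has $O(B)$ wire edges per block. It follows that each vertex is an end of at most $\lambda_{cc'}$ paths for $\{c,c'\}$ in expectation, where $\sum_{c'}\lambda_{cc'}\le K/B$ for each $c$.

The lazy walk is symmetric, so it preserves this bound at each step. It crosses a given edge with probability $O(1/B)$ per visit, and only the $O(B)$ colors of one block use that edge. The middle parts obey the same bounds, by Lemma~\ref{l:path}. This proves the claim on average.

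A single earlier sample contributes at most $K/B$ to the load of any resource other than its own. The samples of one round are independent, so Bernstein's inequality gives the claim with high probability. The same calculation shows that a sample meets the earlier rounds with probability at most $K/B$. A change of one list entry changes $\polylog$ abstract edges and $O(B\log n)$ graphs $H_{cc'}$. This proves Lemma~\ref{l:abs}.

\subsection{Covering the Other Marked Entries}

The absorber is spread unevenly, and this would bias the nibble. We therefore also cover almost all other marked entries, so that what remains is a uniform sample.

Each fill edge becomes \emph{private} to a uniform color of its block that is marked at both its ends. For each color $c$, let $W$ be the set of vertices where $c$ is a marked entry of $L$ that is used neither by the absorber nor by a dock. We match $W$ using the private edges of $c$.

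For each color $c$ of the special cell, we also match the set of vertices whose entry $c$ of $L'$ is not a marked entry of $L$. Here the private edges are the special edges of the block of $c$.

\begin{lemma}\label{l:fill}
For each of these sets $W$, we can cheaply maintain a matching that covers all of $W$ outside a fixed random set $F$ of density $\sqrt\epsilon$.
\end{lemma}
\begin{proof}
The private degrees are at least $\phi^{O(1)}/\delta$. The vertices removed from, or added to, the set of Lemma~\ref{l:res} form at most a $\sqrt\delta$ fraction of each private neighborhood. This follows from the load bound above and from (R3). The default colorings of the absorber and the docks cover equally many vertices on both sides. So we can make the sides of $W$ equal, of size $m$ say, by dropping at most half of $F$ from one of them.

Weight the private edges by $1/(p_xp_y)$ and scale. By Lemma~\ref{l:res} and the matrix Chernoff bound, we obtain an $m\times m$ matrix $R$ with row and column sums in $[1-\delta^{1/3},1]$ and second singular value at most $1-\phi^{O(1)}$. Add a nonnegative matrix $E$ of rank one to make it doubly stochastic. Then $\|E\|\le\delta^{1/3}$.

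Take any current matching and an unmatched vertex $x\notin F$. Let $T$ consist of the unmatched vertices on the other side and the partners of the matched vertices of $F$ on the side of $x$. The sides are equal, so $|T|\ge\sqrt\epsilon\,m/4$. From $x$, alternate between steps of $R$ and matching edges until reaching $T$. Flipping the loop-erased path matches $x$ and unmatches only a vertex of $F$, if any.

To analyze this walk, extend the matching to a bijection and use $R+E$. This chain is doubly stochastic and has a singular value gap. So for some $\ell=\phi^{-O(1)}$, all transition probabilities over $\ell$ or more steps lie in $(1\pm\frac12)/m$. After $2\ell+1$ steps the walk is in $T$ with probability at least $|T|/(2m)$. Any given step is preceded or followed by $\ell$ steps. So the probability of using $E$ in that step and ending in $T$ is $O(\delta^{1/3}|T|/m)$. Hence, with probability $\Omega(\sqrt\epsilon)$, the walk reaches $T$ without using $E$. We repeat until this happens. Each change of the input requires $O(1)$ such paths.
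\end{proof}

\subsection{The Nibble}

The \emph{remaining edges} are those not used so far, that is, by the absorber, the docks or Lemma~\ref{l:fill}. The \emph{remaining entries} are the non-special entries of $L'$ that are not marked entries of $L$. Form a 3-uniform hypergraph on these edges and entries, with triples $\{xy,(x,c),(y,c)\}$ of weight $1/(q(1-\delta)^2p_xp_y)$. Any two points have joint weight at most $q^{-.9}$.

\emph{Entries have weighted degree $1\pm\epsilon^{1/3}$.} A vertex $x$ has $(1-\delta\pm\epsilon^{.4})\deg(x)$ remaining edges, since each edge used so far covers one entry at $x$. Fix a non-special color $c$. Apart from special edges, the edges used in a block depend only on the lists $L$ and marks of the blocks within constant distance of it. Indeed, each of the constantly many rounds above involves only the same or neighboring blocks.

So, except for $q^{o(1)}$ edges, the remaining edges at $x$ are independent of the private coins of the cell of $c$ and of the marks of $c$. Apply (O1) to these neighbors $y$ with weights proportional to $1/p_y$. Then apply a Chernoff bound for the marks, and (R3).

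\emph{Most edges have weighted degree $1\pm\epsilon^{1/4}$.} Put $Y_y(c)=[c\in L_y]/p_y-1$. For $c,c'$ in distinct cells, (O1) gives $|\sum_{y\sim x}Y_y(c)Y_y(c')|\le\epsilon K\deg(x)$. Summing over $c,c'\in L_x$ gives
\[
\sum_{y\sim x}\Bigl(\frac{|L_x\cap L_y|}{qp_xp_y}-1\Bigr)^2\le\epsilon K\deg(x).
\]
The marks and (R3) change these ratios only negligibly. So at most a $\sqrt\epsilon K$ fraction of the edges at each vertex fail. Each edge estimates its degree from $1/\epsilon$ fixed random colors, and we set aside the edges that fail. All weighted degrees are now $1\pm\epsilon^{1/5}$.

\begin{lemma}\label{l:nib}
We can cheaply maintain a matching in this hypergraph that misses $O(\xi q)$ points of any fixed set $A$ of at most $q$ points.
\end{lemma}
\begin{proof}
Let $\theta=\xi^2$ and $f_t=e^{-\theta t}$. Perform $\lceil\theta^{-1}\ln(1/\xi)\rceil$ rounds. In round $t$, each triple of weight $w$ whose points are all alive is activated with probability $\theta w/f_t^2$. The points of activated triples die. An activated triple joins the matching if it meets no other.

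Let $D_t(z)$ be the weight of the triples through $z$ whose other two points are alive, and suppose that $D_t(z)=(1\pm\eta_t)f_t^2$ for all $z$. Two alive points both survive the round with probability $\exp(-2\theta(1\pm\eta_t)\pm q^{-.8})$. One activation changes $D_{t+1}(z)$ by at most $3q^{-.9}$. The sum of these effects, weighted by the activation probabilities, is $O(1)$. The Bernstein form of the bounded differences inequality gives $\eta_{t+1}\le(1+3\theta)\eta_t+q^{-1/3}$. Hence always $\eta_t=O(\epsilon^{1/5}\xi^{-3})\le\xi$. By the same inequality, $O(\xi q)$ points of $A$ survive all rounds.

To count the points of $A$ that die unmatched in one round, reveal the triples meeting $A$ first. The activated ones cover $O(\theta q)$ points. Consider the triples that, when revealed, meet a point already covered in this way. Their activation probabilities sum to $O(\theta^2q)$, and each one that is activated spoils $O(1)$ further points of $A$. Over all rounds, this is at most $\xi q$.

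The coins are persistent, and each point stores the $q^{o(1)}$ triples through it whose coins could ever activate them. A point that is alive in only one of two consecutive versions lies in $O(\theta)$ activated triples of that version in expectation. So the expected number of differing points grows by a factor $1+O(\theta)$ per round, and by $\xi^{-O(1)}$ in total.
\end{proof}

\subsection{Finishing the Coloring}

Color the matched edges. At each vertex, $O(\xi q)$ edges are uncolored and $O(\xi q)$ entries of $L'$ are uncovered. For each color, $O(\xi q)$ neighbors of any vertex have it uncovered. We make two kinds of requests, whose resources are inputs and docks.
\begin{itemize}
\item An uncolored edge requests a uniform color that is an input at both ends. By (O2), there are at least $q/B^3$ choices.
\item An uncovered entry $(x,c)$ requests a uniform dock $xy$ such that $(y,c)$ is an input. By (O1) and (O2), there are at least $q/B^5$ choices. The dock is recolored with $c$, which vacates its two sinks.
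\end{itemize}
The loads are $O(\xi B^5)$, so Lemma~\ref{l:sel} gives disjoint selections. At most $\sqrt\xi N$ inputs and sinks of any color are involved.

Now every edge is colored. With the absorber in its default state, each entry of $L'$ is covered exactly once, except that the selected inputs are covered twice and the vacated sinks are not covered. At each vertex these two sets have equal size, because $|L'_x|=\deg(x)$. In each color they have equal signed size, because every edge has one end on each side and (R2) holds. So Lemma~\ref{l:abs} releases the selected inputs and covers the vacated sinks.

Creating a piece costs a cheap multiple of $Nq\le\phi^{-O(1)}\vol(P)$, and is paid for by its edges. This proves Theorem~\ref{t:piece}.

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run the stages of Lemma~\ref{l:dec} and Theorems~\ref{t:out}, \ref{t:rep} and~\ref{t:piece} in order. Each piece is properly colored from the lists $L'$. At each vertex, these lists and the colors of the thin edges are disjoint subsets of $[q]$. So $G$ is properly colored with $q=\Delta+1$ colors.

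There are constantly many stages, and each is cheap for every fixed input sequence. The expected time of a phase with $T$ updates is therefore $(T+nq)\,2^{O(\log^{.99}n)}$. A complete phase has $n^3\ge nq$ updates and pays for the next restart.

We verify properness locally whenever a color changes. If a check fails, or an update exceeds a large polynomial time bound, we recolor from scratch by Vizing's algorithm after each remaining update of the phase. This happens with probability $n^{-C}$ for a constant $C$ of our choice, so its expected cost is negligible.
\end{proof}

\end{document}
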